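\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Eigenfunctions with few critical points for locally generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yau conjectured that, for a generic metric on a closed manifold, the number of critical points of a Laplace eigenfunction tends to infinity with the eigenvalue. This is known to hold on surfaces. We show that it fails in every dimension $n\geq 8$: in a nonempty open set of smooth metrics on the $n$-torus, a generic metric has infinitely many simple eigenvalues whose eigenfunctions have exactly $2^{n+1}$ critical points.
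\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold. An eigenfunction of frequency $\lambda$ is a nonzero real solution of $\Delta\varphi+\lambda^2\varphi=0$. By a theorem of Uhlenbeck \cite{U}, a generic metric has simple eigenvalues, and its nonconstant eigenfunctions are Morse functions. For such a metric the $j$-th eigenfunction has a well defined finite number $N_j(g)$ of critical points. Here a property is called generic if it holds on a residual set in the $C^\infty$ topology.

Yau \cite[Problem 76]{Y} asked whether the number of critical points grows with the eigenvalue. Jakobson and Nadirashvili \cite{JN} found a metric on $\T^2$ with a sequence of eigenfunctions for which it stays bounded. Their metric has a circle of isometries, and they suggested that growth might still hold generically. Yau then conjectured that $N_j(g)\to\infty$ for generic $g$; see \cite[Section 1.1]{XYZ}.

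The conjecture was recently proved for surfaces. Gu and Yau \cite{GY} showed that, on an orientable surface, a sequence with boundedly many critical points forces a Killing field. Xie, Yau and Zhang \cite{XYZ} obtained a sharp lower bound, linear in $\lambda$, on every closed surface other than a nonflat torus with infinite isometry group. In the opposite direction, Buhovsky, Logunov and Sodin \cite{BLS} constructed eigenfunctions with infinitely many isolated critical points.

In this paper we disprove the conjecture in high dimensions.

\begin{thm}[Main Theorem]
Let $n\geq 8$. There are a nonempty open set $\mathcal U$ of smooth metrics on $\T^n$, whose closure contains the standard flat metric, and a residual subset $\mathcal R\subset\mathcal U$ with the following property. Every $g\in\mathcal R$ has infinitely many eigenvalues for which
\begin{enumerate}
\item the eigenspace is one dimensional, and
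\item the eigenfunction is a Morse function with exactly $2^{n+1}$ critical points.
\end{enumerate}
In particular, the metrics on $\T^n$ with $N_j(g)\to\infty$ do not form a residual set.
\end{thm}

Every Morse function on $\T^n$ has at least $2^n$ critical points, so the count is within a factor two of the topological minimum. We do not settle the dimensions $3\leq n\leq 7$, nor the weaker question whether $\limsup N_j(g)=\infty$ generically.

By Baire's theorem it suffices to produce one such eigenfunction, of arbitrarily high frequency, after an arbitrarily small perturbation of any metric in $\mathcal U$. There are two difficulties. The first is that a wave $e^F\cos\lambda S$ normally has a critical point on each of its roughly $\lambda$ crests. In \cite{JN} this is avoided because the amplitude is constant along the circles of symmetry, while the phase winds once around them. We use the same mechanism, but we have to create the circles without any symmetry. We show that an open set of metrics has an invariant torus with degenerate normal behaviour. A small perturbation then produces a very thin ring of closed geodesics around this torus, and the amplitude of a wave carried by the ring can be made constant along small circles.

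The second difficulty is that critical points count even where the eigenfunction is exponentially small. We therefore prescribe the eigenfunction everywhere, as a sum of four complex waves, each of which is cut off where another one is exponentially larger. The waves are arranged so that their interference creates critical points only near sixteen tori, where they can be counted.

Several of the tools are classical. The invariant torus is found with the counterterms of Moser \cite{Mo}, by Herman's method \cite{B}. The wave on the ring is a Gaussian beam; compare \cite{R}. Handing over from one exponential solution to another goes back to the counterexamples of Pli\'s \cite{P} and Meshkov \cite{Me}. For other recent constructions of exceptional eigenfunctions by small changes of the metric, see the counterexamples to Yau's nodal bound in \cite{O} and, at a fixed frequency, the flexibility theorem of \cite{ADLT}.

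Section 2 contains the invariant torus theorem and four auxiliary lemmas. In Section 3 we construct the wave on the ring (Section 3.1) and the remaining waves (Section 3.2), count the critical points (Section 3.3), and correct the metric (Section 3.4).

\section{Preliminary Lemmas}

We write $n=k+2$ with $k\geq6$, $\T=\R/2\pi\Z$, and $M=\T^k\times\T^2$ with coordinates $(x,y)$. Let $Z=\{y=0\}$. Near $Z$ we regard $y$ as a complex number and put $\vartheta=\arg y$. The number $\eps>0$ is small in terms of $n$, and the constants in $O(\eps)$ depend only on $n$.

We work with the dual metric $G$, so that $G\alpha$ is the vector field dual to a one-form $\alpha$. It is extended complex bilinearly. We put $f=\frac14\log\det G$, so that $dx\,dy=e^{2f}d\mathrm{vol}$. If $e$ is a vector field with $\alpha(e)=1$, then for every vector field $B$ the tensor
\begin{equation}\label{T}
T(B)=B\otimes e+e\otimes B-\alpha(B)\,e\otimes e
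\end{equation}
satisfies $T(B)\alpha=B$. Hence any small change of $G\alpha$ is produced by a small change of $G$.

Our first lemma defines the open set in the Main Theorem. It uses the Nash--Moser theorem in the following form \cite[Theorem III.1.1.3]{H}: if the derivative of a smooth tame map between tame Fr\'echet spaces has a smooth tame family of right inverses, then the map has a smooth tame local right inverse through each point.

\begin{lemma}[Degenerate invariant tori]\label{kam}
There is a nonempty open set $\mathcal U_\eps$ of metrics such that every $G\in\mathcal U_\eps$, after pulling back by a diffeomorphism, has the following properties.
\begin{enumerate}
\item $G$ is $O(\eps)$-close to the flat metric in $C^{10}$, and $f|_Z$ is a Morse function with $2^k$ critical points.
\item There are a constant form $\alpha=I\cdot dx=dx_1+O(\eps)$, a Diophantine vector $\omega\in\R^k$ and real numbers $\Omega,\Omega'$ such that $X=G\alpha$ satisfies
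\begin{equation}\label{nf}
\begin{gathered}
\alpha(X)=1+O(|y|^6),\qquad Xx=\omega+O(|y|),\\
Xy=i(\Omega+\Omega'|y|^2)y+O(|y|^5).
\end{gathered}
\end{equation}
\end{enumerate}
The sets $\mathcal U_\eps$ accumulate at the flat metric as $\eps\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1: frequencies.} Let $c(t)=(1,t,\dots,t^{k-1})$ for $|t|\leq\eps$. Let $(j,m)\in\Z^k\times\Z$ be nonzero, with $|m|\leq5$. The polynomial $j\cdot c(t)+m\eps$ has a coefficient of size at least $c_\eps(1+|j|)$.

Suppose that a curve $(\omega(t),\Omega(t))$ is sufficiently $C^k$-close to $(c(t),\eps)$. Then the interval splits into a bounded number of pieces, on each of which some derivative of $j\cdot\omega+m\Omega$ of order less than $k$ is uniformly bounded away from zero. The standard sublevel estimate \cite{Py} bounds the measure of $\{|j\cdot\omega+m\Omega|<\eta\}$ by $C\eta^{1/(k-1)}$. Summing over $(j,m)$, we find $\gamma>0$ such that every such curve contains a point with
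\begin{equation}\label{dc}
|j\cdot\omega+m\Omega|\geq\gamma(1+|j|)^{-k^2}
\qquad\text{for all }(j,m)\neq0,\ |m|\leq5.
\end{equation}

\emph{Step 2: the model.} Let $Q_1(I)=I_1I_3-I_2^2$ and $Q_2(I)=I_1I_4-I_2I_3$, regarded as constant symmetric tensors. Let $\kappa(y)$ be a cutoff equal to one near $0$, and let $h_0=\eps'\sum\cos x_i$, where $\eps'>0$ is small in terms of $\eps$ and $\gamma$. Put
\begin{align*}
G_0={}&\sum\partial_{x_i}^2+e^{h_0}\sum\partial_{y_i}^2\\
&+\eps\kappa\big(|y|^2Q_1+|y|^4Q_2+\partial_{x_1}\otimes\partial_\vartheta+\partial_\vartheta\otimes\partial_{x_1}\big).
\end{align*}
For this metric $f|_Z=h_0/2$.

We use parameters $(t,p_1,p_2,\omega,\Omega)$ in a compact box $\mathfrak B$ around the curve $(t,0,0,c(t),\eps)$. Set
\[
I=c(t)+(0,0,p_1,p_2,0,\dots,0),\quad \alpha=I\cdot dx,\quad D=\omega\cdot\partial_x+\Omega\partial_\vartheta .
\]
For a vector field $B$, let $JB$ consist of the Taylor polynomials in $y$ of $\alpha(B)$, of $By$ and of $(Bx_2,\dots,Bx_k)$, of degrees $5$, $4$ and $0$ respectively. Call a symmetric tensor $G'$ \emph{normal} if
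\[
J(G'\alpha)=J(D+\Omega'|y|^2\partial_\vartheta)\quad\text{for some }\Omega'\in\R .
\]
Let $B_1,\dots,B_{k+3}$ be the fields $\partial_{x_i}$, $\partial_\vartheta$, $|y|^2\partial_{x_1}$, $|y|^4\partial_{x_1}$, multiplied by $\kappa$. Define $T$ by \eqref{T} with $e=\partial_{x_1}$. Then $G_0-\sum\nu^0_aT(B_a)$ is normal for
\[
\nu^0=\big(I-\omega,\ \eps-\Omega,\ \eps p_1,\ \eps(p_2-tp_1)\big).
\]

\emph{Step 3: a normal form with counterterms.} Let $\mathcal A$ be the Banach algebra of restrictions of functions in $C^k(\mathfrak B)$ to the set \eqref{dc}, with the quotient norm. We let all objects depend on the parameters by taking their components in $C^\infty(M;\mathcal A)$. Fourier series show that this space is tame.

Composition and inversion of maps act separately for each value of the parameters. Lifting the Fourier coefficients to $C^k(\mathfrak B)$ and differentiating $k$ times in the parameters costs a fixed number of derivatives on $M$. So these operations are smooth tame, as in the scalar case \cite[II.2]{H}. By \eqref{T}, the normal tensors form a translate of a tame direct summand.

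Consider the map
\[
(\Phi,G',\nu)\longmapsto\Phi_*G'+\sum\nu_aT(B_a),
\]
where $\Phi$ is a diffeomorphism, $G'$ is normal and $\nu\in\mathcal A^{k+3}$. We work near the preimage of $G_0$ found in Step 2, where $\Phi$ is the identity. For a vector field $\xi$ put $\sigma=\alpha(\xi)$ and $X=G'\alpha$. Then
\[
\mathcal L\xi:=-(L_\xi G')\alpha=[X,\xi]+G'd\sigma,
\qquad \alpha(\mathcal L\xi)=2X\sigma-\xi(\alpha(X)).
\]
To invert the derivative from the right, it is enough to solve
\begin{equation}\label{lin}
J\Big(\mathcal L\xi+\sum\dot\nu_a\,(\Phi^*T(B_a))\alpha+\dot\Omega'|y|^2\partial_\vartheta\Big)=JB
\end{equation}
for given $B$. The rest of the variation is absorbed by $G'$.

Let $\sigma_m$ and $\eta_m$ be the parts of $\sigma$ and $\xi y$ of degree $m$ in $y$. Order the unknowns as
\[
\sigma_0,\ \sigma_1,\ \eta_0,\ \sigma_2,\ \eta_1,\ \dots,\ \sigma_5,\ \eta_4,\ (\xi x_2,\dots,\xi x_k)|_Z .
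\]
Since $G'$ is normal, the system \eqref{lin} is triangular. Its diagonal entries are $2D$ on $\sigma_m$, $D-i\Omega$ on $\eta_m$, and $D$ on the last group. By \eqref{dc}, these operators have tame inverses on all Fourier modes except the resonant ones. The resonant terms are independent of $x$. They are the real multiples of $1,|y|^2,|y|^4$ in the first component, the complex multiples of $y,|y|^2y$ in the second, and the constants in the third. They form a space of real dimension $k+6$.

Take as free quantities $\dot\nu$, $\dot\Omega'$ and the resonant coefficients of $|y|^2$ and $|y|^4$ in $\sigma$. Set the other resonant coefficients equal to zero. Solving \eqref{lin} modulo resonant terms leaves $k+6$ affine equations for these $k+6$ quantities.

Consider their linear part at the base point when $\eps'=0$. The choices $\sigma=|y|^2$ and $\sigma=|y|^4$ produce $2y$ and $4|y|^2y$ in the second component. The quantities $\dot\nu$ and $\dot\Omega'$ produce exactly the remaining resonant terms. So the matrix is invertible over $\mathcal A$. It stays invertible for small $\eps'$ and near the base point. This gives a smooth tame right inverse.

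\emph{Step 4: removing the counterterms.} By the Nash--Moser theorem, every $G$ near $G_0$ equals $\Phi_*G'+\sum\nu_aT(B_a)$, with $\Phi$ near the identity and $\nu$ near $\nu^0$ in $\mathcal A^{k+3}$. Extend $\nu$ to a function on $\mathfrak B$ that is $C^k$-close to $\nu^0$. By the implicit function theorem, $\nu=0$ defines a curve that is $C^k$-close to $(t,0,0,c(t),\eps)$. By Step 1 some point of this curve satisfies \eqref{dc}, and there $\Phi^*G$ is normal. Dividing $\alpha$ by $\sqrt{I\cdot\omega}$ gives \eqref{nf}. Property (1) holds because $\Phi^*G$ is close to $G_0$.
\end{proof}

The next lemma will replace the symmetry used in \cite{JN}.

\begin{lemma}[Levelling an amplitude]\label{level}
Let $X$ and $\alpha$ be a constant rational vector field and a constant one-form on $\T^k$, with $\alpha(X)=1$. There is a dense set of Morse functions $f_0\in C^\infty(\T^k)$ with the following property. If $f(x,\vartheta)$ is sufficiently close to $f_0(x)$ in $C^\infty(\T^k\times\T)$, there are a function $b$ and a vector field $\xi$ tangent to the factors $\T^k$ such that
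\[
Xb=0,\qquad\alpha(\xi)=0,\qquad(\partial_\vartheta+\xi)(f+b)=0.
\]
Both $b$ and $\xi$ tend to zero as $f\to f_0$.
\end{lemma}

\begin{proof}
Write $d'$ for the differential restricted to $\ker\alpha$, and $\pi$ for the quotient map by the circle action generated by $X$. By multijet transversality \cite{GG}, for generic $f_0$ the map $d'f_0$ vanishes transversally along a closed one-dimensional submanifold $\Gamma$, and $\pi|_\Gamma$ is an embedding. Indeed, tangency of $X$ to $\Gamma$ means $d'f_0=d'Xf_0=0$, which is $2(k-1)>k$ conditions. A double point imposes $2(k-1)$ conditions on a space of pairs of dimension $k+1$.

Parametrize $\Gamma$ by $u$. Along it $df_0=p(u)\alpha$, where $p=Xf_0$. Choose $v(u)\in\ker\alpha$ with $d(Xf_0)(v)=1$. Write $f_\vartheta=f(\cdot,\vartheta)$. The implicit function theorem gives nearby curves $\Gamma_\vartheta(u)=\Gamma(u)+t(u,\vartheta)v(u)$ on which $Xf_\vartheta=p(u)$. They satisfy
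\[
\alpha(\partial_u\Gamma_\vartheta)=\alpha(\partial_u\Gamma),\qquad \alpha(\partial_\vartheta\Gamma_\vartheta)=0.
\]
Along the embedded curve $\pi\Gamma_\vartheta$ prescribe the one-jet
\[
b_\vartheta=f_0(\Gamma(u))-f_\vartheta(\Gamma_\vartheta(u)),\qquad db_\vartheta=p(u)\alpha-df_\vartheta .
\]
This covector annihilates $X$, and it is consistent with the $u$-derivative of the prescribed value. So the data extend to a small function on the quotient, depending smoothly on $\vartheta$.

For $F=f+b$, the map $d'F_\vartheta$ vanishes on $\Gamma_\vartheta$. Since it is close to $d'f_0$, it vanishes transversally and nowhere else. Differentiating $F_\vartheta(\Gamma_\vartheta(u))=f_0(\Gamma(u))$ shows that $\partial_\vartheta F=0$ on $\Gamma_\vartheta$. Thus $\partial_\vartheta F$ is a combination of the components of $d'F$ with small smooth coefficients. This defines $\xi$.
\end{proof}

We will have to correct the metric for several waves at once.

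\begin{lemma}[Independent corrections]\label{alg}
At a point where $G$ is $O(\eps)$-close to flat, consider at most three covectors $\zeta_j=\beta_j+i\alpha_j$ and real unit covectors $\nu_j$. Assume that $|\beta_j|\leq\eps$, that $|\alpha_j|\leq2$, and that the $x$-part of $\nu_j$ is $O(\eps)$. Assume also that the $x$-parts of the $\alpha_j$ are $O(\eps)$-close to distinct members of $\{dx_1,\frac35dx_2,\frac35dx_3\}$. Then for $a\in\{0,\frac1{n-2}\}$ the map
\[
P\longmapsto\big(a\tr P+\re P(\zeta_j,\zeta_j),\ P(\nu_j,\alpha_j)\big)_j
\]
on real symmetric tensors is onto. For $a\neq0$ it remains onto if, for one $j$, the number $P(\nu_j,\alpha_j)$ is replaced by the vector $P\alpha_j$.
\end{lemma}

\begin{proof}
By compactness we may take $\eps=0$. Choose vectors $e_j$ in the $x$-directions with $\alpha_i(e_j)=\delta_{ij}$. The tensor \eqref{T} formed with $\alpha_j$ and $e_j$ gives $P\alpha_j$ any value, and it has $P(\alpha_i,\alpha_i)=P(\nu_i,\alpha_i)=0$ for $i\neq j$. For $i\neq j$, the two quantities with index $i$ can be adjusted by such a tensor with $\alpha_j(B)=0$, which does not change $P\alpha_j$. Finally, $\partial_{x_4}\otimes\partial_{x_4}$ changes only the trace.
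\end{proof}

The last two lemmas turn an approximate eigenfunction into an exact one with a simple eigenvalue. For a positive weight $E$, the notation $v=O(\lambda^{-\infty})E$ means that each derivative of $v$ is bounded pointwise by $C_N\lambda^{-N}E$, for every $N$.

\begin{lemma}[Exact eigenfunctions]\label{exact}
Let $g_\lambda$ converge in $C^\infty$ to a metric as $\lambda\to\infty$. Let $\varphi$ and $E>0$ be functions depending on $\lambda$. Assume that they and each of their derivatives are bounded by a power of $\lambda$ times $E$, and that
\[
|\varphi|+|d\varphi|\geq\lambda^{-C}E,\qquad(\Delta_{g_\lambda}+\lambda^2)\varphi=O(\lambda^{-\infty})E .
\]
Then some metric $g_\lambda+O(\lambda^{-\infty})$ has an eigenfunction $\varphi+O(\lambda^{-\infty})E$ of frequency $\lambda$.
\end{lemma}

\begin{proof}
Let $R=(\Delta+\lambda^2)\varphi$ and $\eta=\eta_0(\lambda^{C+1}\varphi/E)$, where $\eta_0\in C_c^\infty(\R)$ equals one near $0$. On the support of $\eta$ we have $|d\varphi|\geq\frac12\lambda^{-C}E$. Put
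\[
\varphi_1=\varphi-\frac{\eta R}{2|d\varphi|^2}\,\varphi^2 .
\]
Then $(\Delta+\lambda^2)\varphi_1=(1-\eta)R+O(\lambda^{-\infty})\varphi=V\varphi_1$, with a smooth function $V=O(\lambda^{-\infty})$.

The constants $(1\pm\lambda^{-2}\|V\|_\infty)^{(n-2)/4}$ are ordered super- and subsolutions of
\[
\Delta w+(\lambda^2-V)w=\lambda^2w^{\frac{n+2}{n-2}} .
\]
So there is a smooth solution between them, and elliptic estimates give $w=1+O(\lambda^{-\infty})$. The Laplacian of $w^{4/(n-2)}g_\lambda$ sends $\varphi_1/w$ to
\[
w^{-\frac{2n}{n-2}}(w\Delta\varphi_1-\varphi_1\Delta w)=-\lambda^2\varphi_1/w.\qedhere
\]
\end{proof}

\begin{lemma}[Simple eigenvalues]\label{simple}
Let $\varphi$ be a Morse eigenfunction of frequency $\lambda>0$ for $g$. There are metrics arbitrarily close to $g$ for which $\varphi$ spans the eigenspace of frequency $\lambda$.
\end{lemma}

\begin{proof}
In a given open neighbourhood of $g$, consider the metrics for which $\varphi$ is an eigenfunction of frequency $\lambda$. Choose one for which the multiplicity is least. Let $P$ be a trace free symmetric endomorphism field with $P\nabla\varphi=0$. The dual metrics $\langle e^{tP}\cdot,\cdot\rangle$ have the same volume form, and they still have $\varphi$ as an eigenfunction. By minimality the eigenvalue does not split. Its first variation therefore gives $\int\langle P\nabla\psi,\nabla\psi\rangle=0$ for every $\psi$ in the eigenspace. Since $n\geq3$ and $P$ is arbitrary, $d\psi\wedge d\varphi=0$.

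Hence $\psi$ is constant on the small level spheres of $\varphi$ around its maximum. For a suitable constant $c$, the function $\psi-c\varphi$ vanishes on one of these spheres, which we take so small that the ball inside has first Dirichlet eigenvalue above $\lambda^2$. Then $\psi=c\varphi$ in the ball, and so everywhere by unique continuation.
\end{proof}

\section{Main Results}

The Main Theorem will follow from a density statement.

\begin{thm}\label{dense}
Let $G\in\mathcal U_\eps$, $l\geq10$ and $\Lambda>0$. Arbitrarily close to $G$ in $C^l$ there is a smooth metric having a Morse eigenfunction of frequency greater than $\Lambda$ with exactly $2^{n+1}$ critical points.
\end{thm}

We work in the coordinates of Lemma \ref{kam} and perturb $G$ finitely many times, keeping the same letter for it. Each perturbation can be made as small in $C^l$ as we wish once the earlier choices are fixed. The frequency is chosen last.

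Our waves have the form
\begin{equation}\label{wave}
u_j=e^{\lambda\psi_j+F_j+i\theta_j},\qquad \theta_j=\lambda S_j+\chi_j .
\end{equation}
Here $\alpha_j=dS_j$ is a closed one-form, $\psi_j$ and $F_j$ are real, and $\chi_j$ is circle valued. We put $\zeta_j=d\psi_j+i\alpha_j$ and $X_j=G\alpha_j$. Each wave will satisfy the eikonal equation
\begin{equation}\label{eik}
G(\zeta_j,\zeta_j)=-1 .
\end{equation}
We call $\Sigma_j=\{d\psi_j=0\}$ the \emph{ridge} of the wave. The transport equation will be needed only there:
\begin{equation}\label{tra}
2X_jF_j+\dv X_j=0\quad\text{on }\Sigma_j .
\end{equation}

\subsection{A wave on a thin ring}

\begin{prop}\label{ring}
There is a rational $I_0$ near $I$ with the following property. Fix any $m_*\in\Z^k$. For all sufficiently small $r>0$, after a small perturbation of $G$, there are:
\begin{enumerate}
\item a hypersurface $\Sigma_0=\{q_0=0\}$, which in the coordinates $(x,y/r)$ converges smoothly to $\T^k\times S^1$ as $r\to0$;
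\item a solution of \eqref{eik} near $\Sigma_0$, with $\psi_0=-q_0^2$ and with $\alpha_0=dx_1+O(\eps)$ cohomologous to $I_0\cdot dx$;
\item a solution $F_0$ of \eqref{tra}, a map $\chi_0$ homotopic to $\vartheta+m_*\cdot x$, and a vector field $Y$ on $\Sigma_0$, with
\[
\alpha_0(Y)=YF_0=0,\qquad Y\chi_0>0 .
\]
\end{enumerate}
The critical set of $F_0$ consists of $2^k$ Morse--Bott circles. Each is an orbit of $Y$ on which $\chi_0$ has degree one.
\end{prop}

\begin{proof}
\emph{Step 1: an invariant vector field.} Using \eqref{T}, change $\Omega$ slightly so that $(\omega,\Omega)\in\R^{k+1}$ is Diophantine. Call a function or vector field \emph{invariant} if it is preserved by the translations of $x$ and the rotations of $y$. On terms of any fixed degree in $y$, the operator $D=\omega\cdot\partial_x+\Omega\partial_\vartheta$ is now invertible modulo invariant terms.

For $j=6,7,\dots$ we perform three substitutions.
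\begin{itemize}
\item Replace $\alpha$ by $\alpha+d\sigma$, with $\sigma$ of degree $j$, to remove the noninvariant terms of degree $j$ in $G(\alpha,\alpha)$.
\item Add a term of degree $j-1$ to $y$, to remove the noninvariant terms of degree $j-1$ in the $y$-component of $X=G\alpha$.
\item Add terms of degree $j-5$ to $x_2,\dots,x_k$, to remove the noninvariant terms of degree $j-5$ in $Xx_2,\dots,Xx_k$.
\end{itemize}
After each substitution we redefine $x_1$ so that $\alpha=I\cdot dx$. The equations to be solved have the operators $2D$, $D-i\Omega$ and $D$. By \eqref{nf}, no substitution disturbs the terms already treated. The total change of coordinates is $(x+O(|y|),\,y+O(|y|^5))$, so it preserves $f|_Z$.

After finitely many steps, $X$ is invariant up to $O(|y|^{l+1})$. We remove the remainder near $Z$ by \eqref{T} and a cutoff with small support. Then, near $Z$,
\begin{equation}\label{inv}
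X=(\omega+w)\cdot\partial_x+(\Omega+o)\partial_\vartheta+a\,(y_1\partial_{y_1}+y_2\partial_{y_2}).
\end{equation}
Here $w,o,a$ are smooth functions of $|y|^2$, with $w(0)=0$, $o(0)=0$, $I\cdot w=O(|y|^6)$ and $a=O(|y|^4)$.

\emph{Step 2: closed orbits.} Choose $m\in\Z^k$ with $m\cdot\omega$ close to $\Omega$. Replace $I$ and $\omega$ by very close rational vectors $I_0$ and $\omega$ with $I_0\cdot\omega=1$, and replace $\Omega$ by $m\cdot\omega$. Replace $w$ by $w-((I_0-I)\cdot w)\omega$. By \eqref{T}, a small perturbation gives \eqref{inv}, with the same vanishing orders, for $\alpha=I_0\cdot dx$. In the coordinates $x$ and $\vartheta'=\vartheta-m\cdot x$ we now have $D=\omega\cdot\partial_x$.

Changing the $yy$-block of $G$ does not change $G\alpha$. So we may also assume that $f_0=f|_Z$ belongs to the dense set of Lemma \ref{level}. It still has $2^k$ critical points.

\emph{Step 3: the ring.} Put $s=|y|^2-r^2$ and $\Sigma_0=\{s=0\}$. Subtract from $w$ the quadratic Taylor polynomial of $I_0\cdot w$ at $r^2$, multiplied by $\omega$. Then subtract from $w$ and $o$ their values at $r^2$, and from $a$ its linear Taylor polynomial at $r^2$. All coefficients of these polynomials are $O(r^2)$. After the corresponding perturbation,
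\[
X=D+O(s),\qquad Xs=O(s^2),\qquad\alpha(X)=1+O(s^3).
\]
Now add $|d(rs^2)|^2\,e\otimes e$ to $G$ near $Z$, where $e=\omega\cdot\partial_x$ in the coordinates $(x,y)$. With fixed cutoffs, all these perturbations tend to zero in $C^\infty$ as $r\to0$. The form $\zeta=i\alpha-d(rs^2)$ satisfies $G(\zeta,\zeta)=-1+O(s^3)$.

For $j\geq3$, adding $d(\sigma s^j)$ to $\zeta$ changes $G(\zeta,\zeta)$ by
\[
2i\big(D\sigma+2irj|ds|^2\sigma\big)s^j+O(s^{j+1}).
\]
The orbits of $D$ are closed, with period independent of $r$. For small $r$ and $j\leq l+1$, the integral of $2rj|ds|^2$ over each orbit lies in $(0,2\pi)$. So the operator in parentheses is invertible on $C^\infty(\Sigma_0;\mathbb C)$, and we can make the error $O(s^{l+2})$.

Write the resulting form as $d\psi_0+i\alpha_0$. Then $\psi_0=-rs^2+O(s^3)=-q_0^2$ for a defining function $q_0$, and $\alpha_0=\alpha+O(s^2)$. For a real tensor $P$,
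\[
P(\zeta_0,\zeta_0)=4q_0^2P(dq_0,dq_0)-P(\alpha_0,\alpha_0)-4iq_0P(dq_0,\alpha_0).
\]
So the error is cancelled by some $P=O(s^{l+1})$. Cutting $P$ off in a sufficiently thin collar makes it small in $C^l$, and gives \eqref{eik} near $\Sigma_0$.

\emph{Step 4: the amplitude.} We have $X_0=D+O(s)$ and $X_0s=O(s^2)$. Since $D$ preserves $dx\,dy$, on $\Sigma_0$ we get $\dv X_0=\dv D=-2Df$. Thus \eqref{tra} holds for $F_0=f+b$ whenever $Db=0$.

As a function of $(x,\vartheta')$, the restriction $f|_{\Sigma_0}$ tends to $f_0$ as $r\to0$. Take $b$ and $Y=\partial_{\vartheta'}+\xi$ from Lemma \ref{level}, and put $\chi_0=\vartheta'+(m+m_*)\cdot x$. Then $Y\chi_0\to1$. Because $YF_0=0$, the critical points of $F_0$ are those of its restrictions to the slices $\vartheta'=\mathrm{const}$. These restrictions are close to the Morse function $f_0$, which gives the last assertion.
\end{proof}

Put $I_1=I_2=(0,\frac35,0,\dots,0)$ and $I_3=(0,0,\frac35,0,\dots,0)$; from now on the subscripts label waves. Choose a basis $m_1,\dots,m_k$ of $\Z^k$ such that $m_1,m_2,m_3$ have the same span as $I_0,I_1,I_3$. We apply Proposition \ref{ring} with $m_*=m_4$.

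\subsection{The remaining waves}

Wave $j$ will be defined near a compact region $U_j$. At each point, let $\Psi$ be the largest of the $\psi_j$ for which the point lies in $U_j$. A wave is \emph{active} where $\psi_j=\Psi$. A \emph{relation} at a point is an identity $\re\sum c_j\zeta_j=0$ among the active waves, with complex $c_j$ not all zero.

\begin{prop}\label{cover}
After a further small perturbation there are solutions of \eqref{eik} on regions $U_0,\dots,U_3$ whose interiors cover $M$, with the following properties.
\begin{enumerate}
\item Wave $0$ is that of Proposition \ref{ring}. Each $\alpha_j$ is cohomologous to $I_j\cdot dx$, and $\psi_j<\Psi$ on $\partial U_j$.
\item For $j=1,2$ we have $\psi_j=\mathrm{const}-\delta q_j^2$, where $\delta>0$ and $dq_j\neq0$. Also $d\psi_3\neq0$. The three ridges are disjoint. The hypotheses of Lemma \ref{alg} hold for the waves defined at each point, with $\nu_j$ the direction of $dq_j$ for $j\leq2$ and of $d\psi_3$ for $j=3$.
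\item Relations occur only on the ridges and on sixteen disjoint tori, called \emph{junctions}. Each junction is a graph over $\T^k$ of slope $O(\eps)$, and $\Psi$ is constant on it. There are three kinds.
\begin{itemize}
\item Four \emph{ends}, where $\Sigma_1$ or $\Sigma_2$ meets the interface with wave $0$. There $d\psi_0$ and $dq_j$ are independent.
\item Eight \emph{corners}, where three waves are active. There the $d\psi_j$ are pairwise independent, and their differences span a plane.
\item Four \emph{folds}, where waves $0$ and $3$ are active. There $d\psi_0$, $d\psi_3$ and their difference are nonzero, and the restriction of $\Psi$ to $\{\psi_0=\psi_3\}$ is Morse--Bott along the junction.
\end{itemize}
\item For $j=1,2$, the ridge $\Sigma_j\cong\T^k\times[0,1]$ carries a solution $F_j$ of \eqref{tra} with $dF_j\wedge\alpha_j\neq0$, which is constant on each of its two ends.
\end{enumerate}
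\end{prop}

\begin{proof}
Viewed in the $y$-torus, the ring is a small circle around the origin. Waves $1$ and $2$ will occupy thin strips that leave this circle along the coordinate axes and return to it. Wave $3$ fills the remaining square and the small disc inside the circle.

Below, ``close'' means $O(\eps)$-close in $C^3$ to the corresponding object for the flat metric and a round ring. For objects at distance $O(r)$ from $Z$, this refers to the coordinates $(x,y/r)$. We choose the small parameters in the order $r,\tau,\rho,\delta,\delta'$. Let $U_0=\{\psi_0\geq-3\tau\}$, a thin collar of $\Sigma_0$. In describing regions we regard $\psi_0$ as $-\infty$ outside $U_0$.

\emph{The strips.} We work on the cover $\T^k\times\R^2$. At each point of $Z$, the implicit function theorem gives a unit covector near $\frac35dx_2+\frac45dy_1$, with $x$-part $\frac35dx_2$, whose geodesic meets $Z+(2\pi,0)$. Let $\eta(x)$ be its $dy_2$-component. These geodesics sweep out a hypersurface $\Sigma$ close to $\{y_2=0\}$. Between the two copies of the ring, each geodesic meets $\{\psi_0=-\tau\}$ transversally, at times $t_0(x)<t_1(x)$. These intersections will be two of the ends.

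Solve $|dS_1|=1$ near $\Sigma$ by characteristics, with the data
\[
S_1=\tfrac35x_2+\eta(x)y_2+\tfrac12\beta(x)y_2^2\quad\text{on }\{y_1=0\}.
\]
Along $\Sigma$, the volume Jacobian $\mathcal J(x,t)$ of the characteristic flow is an affine function of $\beta(x)$. For the flat metric it is proportional to $1+\beta t$. So the equation $\mathcal J(x,t_1)=2\mathcal J(x,t_0)$ determines a smooth function $\beta$ close to a positive constant. Put
\[
F_1=-\tfrac12\log\big(\mathcal J(x,t)/\mathcal J(x,t_0)\big).
\]
This function solves the transport equation, is constant on both ends, and is close to $-\frac12\log(1+y_1/2\pi)$. Hence (4) holds.

Let $q_1$ be the first integral of $X_1$ equal to $y_2$ on $\{y_1=0\}$. Between the two rings put
\[
U_1=\{|q_1|\leq2\rho,\ \psi_0\leq-\tau/2\},\qquad\psi_1=-\tau-\delta q_1^2 .
\]
Define wave $2$ by exchanging $y_1$ and $y_2$. For small $\rho$ the regions $U_1$ and $U_2$ are disjoint.

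\emph{The square and the disc.} Let $U_3$ be $\{\psi_0\leq-\tau/2\}$ with the strips $|q_j|<\rho/2$, $j=1,2$, removed. Its two components lift to a neighbourhood of $\T^k\times[0,2\pi]^2$. On this neighbourhood, solve $|dS_3|=1$ by characteristics, with $S_3$ close to $\frac35x_3+\frac45v\cdot y$, where $v=(1,2)/\sqrt5$. We will take
\[
\psi_3=-\tau-\delta\rho^2+\delta'\xi ,
\]
where $\xi$ is a first integral of $X_3$ approximating $v^\perp\cdot y$.

For small $\delta'$, the region where wave $3$ is active is bounded by four straight sides, four quarter circles and the inner circle. This boundary has eight corners. It is tangent to $X_3$ at two places on the quarter circles and at two places on the inner circle.

To each of these twelve places $C$ assign the value $\xi_C$ of $v^\perp\cdot y$ in the flat picture, and put $\Psi_C=-\tau-\delta\rho^2+\delta'\xi_C$. Define the torus $C$ by
\[
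\psi_0=\psi_j=\Psi_C\ \text{ at a corner},\qquad
\psi_0=\Psi_C,\ X_3\psi_0=0\ \text{ at a tangency}.
\]
We claim that $\xi$ can be chosen equal to $\xi_C$ on each $C$.

The space of rays of $X_3$ has coordinates $(\bar x,\xi^0)\in\T^k\times\R$, with $\xi^0$ close to $v^\perp\cdot y$. The four copies of $Z$ project to graphs $\xi^0=a(\bar x)$ that are close to four distinct constants. Subtracting the deviations with fixed cutoffs gives a first integral $\xi^1$ that takes its flat value on each copy of $Z$.

Near one copy of $Z$, subtract this value from $\xi^1$. The nearby tori $C$ that belong to one component of $U_3$ project to graphs $\xi^1/r=b_C(\bar x)$. These graphs are close to distinct members of $\{\pm1/\sqrt5,\pm2/\sqrt5,\pm1\}$. Subtracting the deviations with fixed cutoffs in $\xi^1/r$ gives $\xi$. We have $d\xi=v^\perp\cdot dy+O(\eps)$. Near each copy of $Z$, the function $\xi/r$ is close to its flat model up to a constant. The function $\xi$ converges smoothly as $\delta'\to0$ and then $\delta\to0$.

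\emph{Verification of (1)--(3).} For $\delta'\ll\delta\ll1$, properties (1) and (2) follow from the definitions. On an interface between two waves, the two differentials $d\psi_j$ have very different sizes. So the interfaces are smooth hypersurfaces, and they meet transversally at the eight corners and nowhere else.

The directions $\nu_j$ on an interface are uniformly transverse, except near the four tangencies. Away from the tangencies, the common level sets of the corresponding functions $q_j$ or $\xi$ are therefore graphs of slope $O(\eps)$.

Near a tangency, use $(x,\vartheta)$ as coordinates on the interface. The function $\xi/r$ is close to a function of $\vartheta$ with one nondegenerate critical point. It is critical along $C$, because $d\xi$ and $d\psi_0$ both annihilate $TC$ and $X_3$. Hence it is Morse--Bott along $C$, it has no other critical points, and $|\partial_x\xi|=O(|\partial_\vartheta\xi|)$. Its other level sets thus have slope $O(r)$ in the coordinates $(x,y)$.

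The active forms $\alpha_j$ are independent on any graph of slope $O(\eps)$. Restricting a relation to a common level set therefore shows that the $c_j$ are real. So the active $d\psi_j$ are dependent, which happens only on ridges and junctions. This proves (3).

\emph{The eikonal equation.} For $j\geq1$, the function $\psi_j$ is a first integral of $X_j$. So the only error in \eqref{eik} is the real term $|d\psi_j|^2=O(\delta^2)$. Cut these errors off just outside $U_j$. By Lemma \ref{alg} with $a=0$ and a partition of unity, they are cancelled by a change of $G$ of size $O(\delta^2)$ which preserves \eqref{eik} for wave $0$. This change vanishes near $\Sigma_0$, and it vanishes to second order on $\Sigma_1$ and $\Sigma_2$. So \eqref{tra} is preserved too.
\end{proof}

\subsection{Counting the critical points}

From now on the metric and the forms $\zeta_j$ are fixed. We let $\lambda\to\infty$ through the values for which all $\lambda I_j$ lie in $\Z^k$, so that the waves \eqref{wave} are single valued. We first complete the definition of $F_j$ and $\chi_j$.

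\emph{Near the ring.} Use a product neighbourhood of $\Sigma_0$ whose $q_0$-lines are tangent to $\ker\alpha_0$. Extend $F_0$ and $\chi_0$ independently of $q_0$.

\emph{Phases near a junction $C$.} On $C$, the active forms are $\alpha_j=I_j\cdot dx+d\sigma_j$ with $d\sigma_j=O(\eps)$. Choose vectors $e_j\in\R^k$ dual to the active $I_j$, and replace $x$ by $x+\sum\sigma_je_j$. Then $\alpha_j|_C=I_j\cdot dx$. Extend $x$ to a tubular neighbourhood of $C$, and there put
\[
\chi_0=m_4\cdot x,\qquad\chi_1=\chi_2=m_5\cdot x,\qquad\chi_3=m_6\cdot x .
\]
Suppose that $d$ waves are active on $C$. The active phases $\theta_j$, together with the $k-d$ functions $m_i\cdot x$ that are not used as active $\chi_j$, form a global coordinate system on $C$. Indeed, each $\lambda I_j$ is an integer combination of $m_1,m_2,m_3$. Let $h$ be a fixed smooth function on $M$ that vanishes near $\Sigma_0$ and equals, near each $C$, the sum of the cosines of these $k-d$ functions.

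\emph{Amplitudes near a corner or a fold.} On $C$ there is a unique identity $\sum c_j(x)\,d\psi_j=0$ with $\sum c_j=1$, and no $c_j$ vanishes. Put $F_j=\log|c_j(x)|$. The function
\begin{equation}\label{D1}
\sum\operatorname{sgn}(c_j)|u_j|=\sum c_j(x)e^{\lambda\psi_j}
\end{equation}
is then a nonzero constant on $C$, and it is critical along $C$.

\emph{Amplitudes near an end.} Suppose that the end lies on $\Sigma_1$. Take coordinates $(x,p,q)$ with $\psi_0=-\tau+p$ and $\psi_1=-\tau-q^2$. Extend $F_1$ independently of $q$. Let $F_C$ be its constant value on $C$, and let $a(x)=\partial_pF_1|_C$, which is nonzero by Proposition \ref{cover}(4). Put $F_0=F_C+\log(|a|/\lambda)$. Then add $-\log(1-a/\lambda)$ to both $F_0$ and $F_1$. Direct differentiation shows that
\begin{equation}\label{D2}
|u_1|-\operatorname{sgn}(a)|u_0|
\end{equation}
is a nonzero constant on $C$ and is critical along $C$.

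These prescriptions have compatible homotopy classes, and we extend them to the regions $U_j$ with fixed cutoffs. Then $\chi_j$ is independent of $\lambda$, and $F_j=O(\log\lambda)$ in every $C^m$ norm. Near its ridge, $F_j$ is a fixed solution of \eqref{tra} plus $O(\lambda^{-1})$.

Choose cutoffs $\kappa_j\geq0$, supported in the interior of $U_j$ and equal to one near the set where wave $j$ is active. Put
\[
\varphi=\re\sum\kappa_ju_j,\qquad E=\sum\kappa_j|u_j| .
\]
Near any point where wave $j$ is not active, $u_j=O(\lambda^{-\infty})E$.

\begin{prop}\label{count}
There are constants $K\geq1$ and $C_0$ such that, for large $\lambda$, every function
\[
\tilde\varphi=e^{\lambda^{-K}h}\varphi+O(\lambda^{-\infty})E
\]
is a Morse function with exactly $2^{n+1}$ critical points, and satisfies $|\tilde\varphi|+|d\tilde\varphi|\geq\lambda^{-C_0}E$.
\end{prop}

\begin{proof}
\emph{Step 1: localization.} Consider a convergent sequence of points at which $|d\varphi|\leq\lambda^{-3}E$, with $\lambda\to\infty$. Any subsequential limit of $(u_j/E)_j$ is a relation at the limit point. So that point lies on an active part of a ridge or on a junction.

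It cannot lie on $\Sigma_1$ or $\Sigma_2$ away from the ends. Indeed, only one wave is active there, and modulo $dq_j$,
\[
d\re u_j=\re u_j\,dF_j-\im u_j\,(\lambda\alpha_j+d\chi_j).
\]
By Proposition \ref{cover}(4), this is at least a constant times $E$. Hence $|d\varphi|>\lambda^{-3}E$ outside any fixed neighbourhood of $\Sigma_0$ and the junctions.

Near each of these sets, let $\varphi^\flat$ be the real part of the sum of the waves that are active on it. We will find the critical set $\mathcal C$ of $\varphi^\flat$ and show that
\begin{equation}\label{loj}
|d\varphi^\flat|\geq\lambda^{-C_1}E\operatorname{dist}(\cdot,\mathcal C),
\qquad |\varphi^\flat|\geq E/C_1\ \text{ on }\mathcal C .
\end{equation}
Only points with $|d\varphi^\flat|\leq\lambda^{-3}E$ need to be examined.

\emph{Step 2: the ring.} Here $\varphi^\flat=e^{-\lambda q_0^2+F_0}\cos\theta_0$, and
\[
Y\varphi^\flat=-|u_0|\,(Y\chi_0)\sin\theta_0 .
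\]
So $|d\varphi^\flat|/E$ controls $|\sin\theta_0|$. Up to a power of $\lambda$, it then also controls $|q_0|$ and $|dF_0|$. Thus $\mathcal C=\{q_0=0,\ dF_0=0,\ \sin\theta_0=0\}$, and \eqref{loj} holds. On each critical circle of $F_0$ we have $d\theta_0=d\chi_0$, so $\theta_0$ increases monotonically by $2\pi$. Hence $\mathcal C$ consists of $2^{k+1}$ points.

\emph{Step 3: corners and folds.} Let $\mathcal C\subset C$ be the set where the active $u_j$ are real, with the signs in \eqref{D1} or with all the opposite signs. It consists of two tori of dimension $k-d$, and $\varphi^\flat$ is critical on it.

Write points near $C$ as $(x,z)$, with $z\in\R^2$ and $C=\{z=0\}$. By Step 1, at the points to be examined, $z$ is near $0$ and $w_j=u_j/\varphi^\flat$ is near $c_j(x)$. We treat $z$ and the complex numbers $w_j$ as unknowns, and $x$ as a parameter. Fix an active index $i$, and consider the system
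\begin{gather*}
\re\sum w_j\big(\zeta_j+\lambda^{-1}(dF_j+\sqrt{-1}\,d\chi_j)\big)=0
\ \text{ on }\partial_{z_1},\ \partial_{z_2}\text{ and the }e_j,\\
\psi_j-\psi_i=\lambda^{-1}\big(\log|w_j/w_i|-F_j+F_i\big)\ \ (j\neq i),
\qquad\re\sum w_j=1 .
\end{gather*}
This is a system of $2d+2$ real equations in $2d+2$ real unknowns. It is smooth in $\lambda^{-1}$ up to $\lambda^{-1}=0$, and $(z,w)=(0,c(x))$ solves it for every $\lambda$.

We check that this solution is nondegenerate at $\lambda^{-1}=0$. Let $(\dot z,\dot w)$ lie in the kernel of the linearization. The vector $\dot z$ is tangent to the set where the active $\psi_j$ agree. At a corner this forces $\dot z=0$.

At a fold, freeze the $c_j$ at the point considered. The Hessian of $\sum c_j\psi_j$ restricts on the interface to the Hessian of $\Psi$, whose kernel is $TC$. The equations on the $e_j$ therefore give $\im\dot w=0$. Evaluating the linearized form on $\dot z$ then gives $\operatorname{Hess}\Psi(\dot z,\dot z)=0$. So again $\dot z=0$.

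In both cases it follows that $\dot w$ is real, with $\sum\dot w_jd\psi_j=0$ and $\sum\dot w_j=0$. Hence $\dot w=0$.

The actual values of $(z,w)$ satisfy the system up to $O(|d\varphi^\flat|/E)$. By the inverse function theorem, $z$ and $w-c(x)$ obey the same bound. Since the $\theta_j$ are coordinates on $C$ with polynomially bounded distortion, this gives \eqref{loj}.

\emph{Step 4: ends.} Define the two tori $\mathcal C$ in the same way, using \eqref{D2}. We have
\begin{align*}
d\varphi^\flat={}&\re\big[u_0(\lambda\,dp+i\lambda\alpha_0+O(1))\big]\\
&+\re\big[u_1(-2\lambda q\,dq+dF_1+i\lambda\alpha_1+i\,d\chi_1)\big].
\end{align*}
The forms $dp,dq,\alpha_0,\alpha_1$ are independent. So at the points to be examined, the quantities
\[
w=\lambda u_0/\re u_1,\qquad t=\lambda\im u_1/\re u_1,\qquad q'=\lambda q
\]
are bounded. Since $dF_1=a\,dp+O(\lambda^{-1})$ on $C$, the number $w$ is near $-a\neq0$.

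Evaluate $d\varphi^\flat/\re u_1$ on $\partial_p,\partial_q,e_0,e_1$, and add the equation that expresses $|u_0/u_1|$ in terms of $w$ and $t$. This gives five real equations for $(p,q',w,t)$. They are smooth in $\lambda^{-1}$, because the factor $\lambda$ in $w$ cancels the factor $\lambda^{-1}$ in $e^{F_0}$. At $\lambda^{-1}=0$ they reduce to
\[
p=0,\qquad(\re w+a)\,dp-2q'\,dq-\im w\,\alpha_0-t\,\alpha_1=0 .
\]
The solution $(0,0,-a,0)$ is unique and nondegenerate, and by \eqref{D2} it is a solution for every $\lambda$. As in Step 3, \eqref{loj} follows.

\emph{Step 5: the perturbation.} By \eqref{loj}, $\varphi^\flat$ is Morse--Bott along $\mathcal C$. Near each component of $\mathcal C$, divide by the critical value. Within distance $\lambda^{-1}$ of that component, the derivatives of $\varphi^\flat$ are then bounded by powers of $\lambda$. So are the inverse of its normal Hessian and the coordinate changes used above. These powers do not depend on $K$.

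For large $K$, \eqref{loj} confines the critical points of $\tilde\varphi$ to distance $\lambda^{-K+C_2}$ from $\mathcal C$, and it gives the stated lower bound. Solving the normal equations by the implicit function theorem reduces $\tilde\varphi$ to the function
\[
1+\lambda^{-K}h|_{\mathcal C}+O(\lambda^{-2K+C_3})\quad\text{in }C^2 ,
\]
where $C_2$ and $C_3$ are independent of $K$.

Take $K$ large. Each isolated point of $\mathcal C$ then gives one nondegenerate critical point. On each torus, $h$ is the sum of the cosines of its $k-d$ coordinates, so the torus gives $2^{k-d}$ nondegenerate critical points. There are eight junctions with $d=2$ and eight with $d=3$, and each contains two tori. The total is
\[
2^{k+1}+16\cdot2^{k-2}+16\cdot2^{k-3}=2^{k+3}=2^{n+1}.\qedhere
\]
\end{proof}

From now on we add $\lambda^{-K}h$ to every $F_j$, so that $\varphi$ includes the factor $e^{\lambda^{-K}h}$.

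\subsection{Correction of the metric}

\begin{prop}\label{correct}
There are metrics $G_\lambda\to G$ in $C^\infty$ whose Laplacians satisfy $(\Delta+\lambda^2)\varphi=O(\lambda^{-\infty})E$.
\end{prop}

\begin{proof}
For a symmetric tensor $H$ near $G$, put $\mu(H)=(\det H/\det G)^{1/(n-2)}$. The dual metric $H/\mu$ has Laplacian $\mu^{-1}\dv(H\,d\,\cdot)$, where the divergence is that of $G$. Let $\tilde\zeta_j=\zeta_j+\lambda^{-1}(dF_j+i\,d\chi_j)$. Then
\[
\dv(H\,du_j)+\lambda^2\mu u_j=\lambda^2R_ju_j,
\]
where
\[
R_j=\mu(H)+H(\tilde\zeta_j,\tilde\zeta_j)+\lambda^{-1}\dv(H\tilde\zeta_j).
\]
Write $O_p$ for a family each of whose $C^m$ norms is bounded by $\lambda^{-p}$ times a power of $\log\lambda$. We show by induction on $p\geq1$ that some $H=G+O_1$ satisfies
\begin{equation}\label{ind}
R_j=O_p\ \text{ on }U_j,\qquad\im R_j=O_{p+1}\ \text{ on }\Sigma_j .
\end{equation}
For $p=1$ we can take $H=G$, by \eqref{eik} and \eqref{tra}.

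Assume \eqref{ind}. Adding $P=O_p$ to $H$ changes $R_j$ by
\begin{equation}\label{change}
\frac{\tr P}{n-2}+\re P(\zeta_j,\zeta_j)+2iP(d\psi_j,\alpha_j)+O_{p+1}.
\end{equation}
The form $d\psi_j$ vanishes only on $\Sigma_j$, and it vanishes simply there. By \eqref{ind}, $\im R_j$ is divisible by $q_j$ up to $O_{p+1}$. So Lemma \ref{alg} and a partition of unity give $P=O_p$ after which $R_j=O_{p+1}$ for all $j$.

It remains to improve $\im R_j$ on the ridges. They are disjoint, so we can treat them separately. Let $W=O_p$ be a vector field on $U_j$, supported near $\Sigma_j$ and tangent to the level sets of $q_j$. The second part of Lemma \ref{alg} gives $P=O_p$, supported near $\Sigma_j$, such that $P\alpha_j=W$ and the leading terms in \eqref{change} vanish for every wave. On $\Sigma_j$, adding $P$ changes $\im R_j$ by
\[
\lambda^{-1}(2WF_j+\dv W)+O_{p+2}.
\]
The expression in parentheses is the divergence of $W|_{\Sigma_j}$ with respect to the measure $d\mathfrak m_j=e^{2F_j}d\mathrm{vol}/|dq_j|$, where $d\mathrm{vol}$ is now the induced volume on $\Sigma_j$.

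On $\Sigma_1$ and $\Sigma_2$ every function is such a divergence, by integration along the interval factor. On the closed connected manifold $\Sigma_0$, we have to check that
\begin{equation}\label{mean}
\int_{\Sigma_0}\im R_0\,d\mathfrak m_0=O_{p+2}.
\end{equation}
Now $\lambda^2|u_0|^2\im R_0=\dv\im(\bar u_0H\,du_0)$. Its integral over $U_0$ is a boundary term, which is exponentially small. Since $|u_0|^2=e^{-2\lambda q_0^2+2F_0}$ and $R_0=O_{p+1}$, Laplace's method in $q_0$ gives \eqref{mean}. We can therefore choose $W=O_p$ so that $\im R_j=O_{p+2}$ on each ridge. This completes the induction.

Stopping at a stage $p(\lambda)$ that tends to infinity slowly enough, we obtain $H\to G$ in $C^\infty$ and $R_j=O(\lambda^{-\infty})$. The terms containing derivatives of the cutoffs $\kappa_j$ are supported where wave $j$ is not active, so they are $O(\lambda^{-\infty})E$. Take $G_\lambda=H/\mu(H)$.
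\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
Make the perturbations of Propositions \ref{ring} and \ref{cover}. By Propositions \ref{count} and \ref{correct}, Lemma \ref{exact} applies to $\varphi$. It gives metrics converging to the perturbed $G$, with exact eigenfunctions $\varphi+O(\lambda^{-\infty})E$ of frequency $\lambda$. For large $\lambda$, Proposition \ref{count} shows that these are Morse functions with $2^{n+1}$ critical points.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\mathcal U$ be the union of the sets $\mathcal U_\eps$ over all small $\eps$. For $\Lambda\in\mathbb N$, let $\mathcal O_\Lambda\subset\mathcal U$ be the set of metrics having a simple eigenvalue greater than $\Lambda^2$ whose eigenfunction is Morse with $2^{n+1}$ critical points.

A simple eigenvalue depends continuously on the metric, and so does its eigenfunction in $C^2$. Hence $\mathcal O_\Lambda$ is open. It is dense in $\mathcal U$ by Theorem \ref{dense} and Lemma \ref{simple}. Thus $\mathcal R=\bigcap_\Lambda\mathcal O_\Lambda$ is residual in $\mathcal U$. By Baire's theorem it meets every residual set of metrics, which gives the last assertion.
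\end{proof}

\end{document}
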